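# Restricted invertibility in Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain and Tzafriri proved that a bounded matrix with unit diagonal on $\ell_p^n$ is well invertible on a set of coordinates of size proportional to $n$. For an arbitrary unconditional basis they obtained sets of size $n^{1-\varepsilon}$. We show that proportional size cannot be reached, even for unconditional sequences in $L_p$, $p\ne2$. We find the sharp relation between the size of the set and the norm of the inverse. We also show that two $n$-dimensional spaces with 1-unconditional bases are at Banach–Mazur distance at most $n^{5/9+o(1)}$.

## 1. Introduction

A family of finite-dimensional spaces with 1-unconditional bases has the *restricted invertibility property* if for every $M$ there are $\delta>0$ and $D$ such that the following holds. If $T$ is an operator on an $n$-dimensional member of the family, $\|T\|\le M$, and the matrix of $T$ has unit diagonal, then some principal submatrix of size at least $\delta n$ has an inverse of norm at most $D$.

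In 1987 Bourgain and Tzafriri [3] established this property for the spaces $\ell_p^n$, $1\le p\le\infty$. For $p=2$ it was later strengthened to the paving theorem of Marcus, Spielman and Srivastava [12], which solved the Kadison–Singer problem. In Section 6 of [3], Bourgain and Tzafriri treated arbitrary unconditional bases. There they found a submatrix of size $n^{1-\varepsilon}$, with $D$ depending on $M$ and $\varepsilon$. Whether proportional size is possible was left open, and we know of no later improvement.

We answer this question in the negative. For every $p\ne2$, $1\le p<\infty$, the property fails for 1-unconditional sequences in $L_p$ (Theorem 4.3). For general lattices, the best constant for sets of size $\delta n$ satisfies
$$\log D\asymp\frac{\log n}{\log(1/\delta)}$$
(Theorem 5.1). Thus the power loss in [3] is necessary, and for proportional sets the inverse can be as large as a power of $n$.

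Two of our tools also appear in Casazza and Kalton [4, Lemma 3.3]. They factor a probability vector by Lozanovskii's theorem and apply Krivine's inequality to both factors. The behaviour of an operator near a given pair of vectors is then governed by Euclidean estimates. In Section 3 we give a reduction to Euclidean estimates that works in both directions. An operator on a lattice is controlled by the weighted Hilbert norms in which it is bounded. Conversely, any finite family of such norms can be built into one subspace of $L_p$. The question thereby becomes whether one set of coordinates can serve many weights at once. In Section 4 we show, using graphs of large girth, that it cannot.

Section 6 uses the same normalization on a second problem. Tomczak-Jaegermann [13] proved that $n$-dimensional symmetric spaces are within distance $C\sqrt n$ of each other. For unconditional bases the best bound known to us is that of Lindenstrauss and Szankowski [9], namely $C_\varepsilon n^{\alpha+\varepsilon}$ with a constant $\alpha\le2/3$. The true order is conjectured to be close to $\sqrt n$ (see [7]). We obtain the exponent $5/9$ (Theorem 6.1), which does not settle that conjecture.

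## 2. Definitions and notation

Scalars are real and $[n]=\{1,\dots,n\}$. A *lattice* is a space $\mathbb R^I$, $I$ finite, normed so that the unit vectors are 1-unconditional. Its unit ball is $B_X$. Products, quotients and roots of vectors are taken coordinatewise.

For a matrix $T$ and $\sigma\subset I$, the principal submatrix $T_\sigma$ acts on the corresponding coordinate subspace. We put $\|T_\sigma^{-1}\|=\infty$ if it is singular. Rescaling the basis vectors changes neither these norms nor the diagonal, so we do not require bases to be normalized.

A *weight* is a strictly positive vector $w$. We write $\|x\|_w=\|wx\|_2$, so the dual norm is $\|\cdot\|_{1/w}$. The operator norm $\|S\|_w$ is the $\ell_2$-norm of the matrix $(w_is_{ij}/w_j)$.

We use four known results.

**Lozanovskii's theorem** [11]. For a lattice $X$ on $[n]$, the constant vector $1/n$ is a product $xy$ with $\|x\|_X=\|y\|_{X^*}=1$. Hence, after rescaling the basis,
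$$\|x\|_1/n\le\|x\|_X\le\|x\|_\infty\qquad(x\in X).$$
We then say that $X$ is in *normal position*.

**Krivine's inequality** [10, Theorem 1.f.14]. For an operator $S$ on a lattice,
$$\Big\|\Big(\sum|Sx_j|^2\Big)^{1/2}\Big\|\le K_G\|S\|\,\Big\|\Big(\sum|x_j|^2\Big)^{1/2}\Big\|.$$

**Paving** [12]. If $S$ has zero diagonal and $r\ge1$, the index set splits into at most $r$ sets $\sigma$ with $\|S_\sigma\|_2\le C_0r^{-1/8}\|S\|_2$, where $C_0$ is absolute. This is the self-adjoint theorem of [12], applied to the real and imaginary parts of $S$. It holds equally for each norm $\|\cdot\|_w$.

**Signings** [2]. The edges of a graph of maximum degree $d$ can be given signs so that the signed adjacency matrix has $\ell_2$-norm $O(\sqrt{d\log^3d})$.

## 3. Lattice norms and families of weights

The first lemma is a change of density of a familiar kind. The case of $L_p$ is due to Johnson and Jones [8], and lattice versions go back to Pisier and Rubio de Francia. We include a proof.

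**Lemma 3.1.** *Let $S$ be an operator on a lattice $X$, and let $x\in B_X$ and $y\in B_{X^*}$ be strictly positive. Then there is a weight $w$ with*
$$\|S\|_w\le2K_G\|S\|_X,\qquad\|x\|_w\le\sqrt2,\qquad\|y\|_{1/w}\le\sqrt2.$$

*Proof.* Assume $\|S\|_X=1$. Let $\mathcal K$ be the compact convex set of pairs $(u,v)\in B_X\times B_{X^*}$ with $u\ge x/2$ and $v\ge y/2$. Fix $(u,v)\in\mathcal K$. Krivine's inequality and the estimate $\|(uz)^{1/2}\|\le\|u\|^{1/2}\|z\|^{1/2}$ give, for all finite families,
$$\sum_j\langle S\xi_j,\eta_j\rangle\le\frac{K_G}2\Big(\Big\|\sum_j\xi_j^2/u\Big\|_X+\Big\|\sum_j\eta_j^2/v\Big\|_{X^*}\Big).$$
By the minimax theorem there are nonnegative $u'\in B_X$ and $v'\in B_{X^*}$ such that
$$\langle S\xi,\eta\rangle\le\frac{K_G}2\big(\langle\xi^2/u,v'\rangle+\langle u',\eta^2/v\rangle\big)\qquad\text{for all }\xi,\eta.$$
The set of such pairs $(u',v')$ is convex, and the correspondence has closed graph. By Kakutani's fixed point theorem we may arrange that $u=(x+u')/2$ and $v=(y+v')/2$.

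Put $w^2=v/u$. Then $\langle S\xi,\eta\rangle\le K_G(\|\xi\|_w^2+\|\eta\|_{1/w}^2)$, so $\|S\|_w\le2K_G$. Also $\|x\|_w^2\le2\langle x,v\rangle\le2$, and likewise for $y$. ∎

Applying the lemma to the moduli of a test vector and a test functional gives the following.

**Proposition 3.2.** *If $S$ and $R$ are operators on a lattice $X$, then*
$$\|R\|_X\le2\sup\{\|R\|_w:\ \|S\|_w\le2K_G\|S\|_X\}.$$

So restricted invertibility would hold in all lattices if one set $\sigma$ worked for all weights in which the operator is bounded. The next theorem is the converse. Making different norms visible on different vectors is an idea we take from Davis [5], and norms defined by partitions and weights are studied in [1].

**Theorem 3.3.** *Let $1\le p<\infty$, $p\ne2$, and $0<c<1$. Let $W$ be a finite set of weights on $[m]$. Then there are $N$ and a lattice $X$ on $[N]\times[m]$, isometric to a subspace of $L_p$, with the following properties.*

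1. *$\|I\otimes R\|_X\le\max_{w\in W}\|R\|_w$ for every $m\times m$ matrix $R$.*
2. *If $w\in W$, $\Gamma\subset[N]$ and $|\Gamma|\ge cN$, then there are $A\subset\Gamma$ and $\gamma>0$ such that*
$$\gamma\|\xi\|_w\le\|1_A\otimes\xi\|_X\le2\gamma\|\xi\|_w\qquad(\xi\in\mathbb R^m).$$

*Proof.* Identify $[N]$ with the cube $[s]^W$, where $s$ is large. For $w\in W$ define a partition $\mathcal P_w$ of the cube. If $p>2$, its cells are the lines in direction $w$. If $p<2$, they are the level sets of the $w$-th coordinate. For $x=(x_a)_{a\in[N]}$ with $x_a\in\mathbb R^m$, put
$$\|x\|_X^p=\sum_{w\in W}\ \sum_{C\in\mathcal P_w}\Big(\sum_{a\in C}\|x_a\|_w^2\Big)^{p/2}.$$
This lattice is isometric to a subspace of $\ell_p(\ell_2)$, hence of $L_p$. Property (1) is immediate.

For (2), some line in direction $w$ meets $\Gamma$ in a set $A$ with $|A|\ge cs$. In $\|1_A\otimes\xi\|_X^p$, the term belonging to $w$ equals $|A|^{\max(1,p/2)}\|\xi\|_w^p$. The term belonging to $w'\ne w$ equals $|A|^{\min(1,p/2)}\|\xi\|_{w'}^p$. If $s$ is large in terms of $W$, $p$ and $c$, the first term exceeds the sum of the others for every $\xi\neq0$. Take $\gamma=|A|^{\max(1/p,1/2)}$. ∎

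## 4. Applications to subspaces of $L_p$

We need sparse graphs in which every large set carries many edges. The deletion method of Erdős [6] provides them.

**Lemma 4.1.** *There is $d_0$ such that the following holds for $d\ge d_0$, $g\ge3$ and $n\ge d^g$. There is a graph on $[n]$, of maximum degree at most $d$ and with no cycle of length at most $g$, in which every set of at least $d^{-1/8}n$ vertices contains a nonempty subgraph of minimum degree at least $2d^{3/4}$.*

*Proof.* Choose edges independently with probability $d/(4n)$. A set of $s\ge d^{-1/8}n$ vertices spans at least $d^{7/8}s/10$ edges in expectation. By Chernoff's inequality it spans fewer than $d^{7/8}s/20$ with probability at most $\exp(-d^{3/4}n/80)$. For large $d$, with probability greater than $1/2$, this happens for no such set.

The expected number of cycles of length at most $g$ is at most $d^g\le n$. For large $d$, the expected number of edges at vertices of degree greater than $d$ is also at most $n$. So with probability at least $1/2$, deleting at most $4n$ edges removes all short cycles and large degrees.

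After the deletion, each set as above still spans at least $(d^{7/8}/20-4d^{1/8})s\ge2d^{3/4}s$ edges. Finally, every graph has a subgraph whose minimum degree is at least its ratio of edges to vertices. ∎

**Lemma 4.2.** *Let $0<\delta,\varepsilon<1$. There are $m$, an $m\times m$ matrix $S$ with zero diagonal, and a finite set $W$ of weights, such that:*

1. *$\|S\|_w\le2$ for every $w\in W$;*
2. *for every $\tau\subset[m]$ with $|\tau|\ge\delta m$ there are $w\in W$ and $\xi\ne0$, supported in $\tau$, with $\|(I-S)\xi\|_w\le2\varepsilon\|\xi\|_w$.*

*Proof.* Fix an integer $k\ge\max(2,\varepsilon^{-2})$. Take a graph on $[m]$ from Lemma 4.1, with $d\ge\max(d_0,\delta^{-8})$ and $g=2k$. Put $\theta=\varepsilon/m$, and let $S$ be $\theta^{k+1}$ times the adjacency matrix.

We attach a weight to each path $\pi=(v_0,\dots,v_k)$. Give length $k+1$ to the directed edges $v_{j-1}\to v_j$, and length $k$ to all other directed edges. Let $\phi(u)$ be the least length of a walk from $v_0$ to $u$, truncated at $k(k+1)$.

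There is no cycle of length at most $2k$. Hence any walk from $v_0$ to $v_j$, other than the one along $\pi$, has at least $j+1$ edges. Its length is then at least $(j+1)k\ge j(k+1)$. It follows that $\phi(v_j)=j(k+1)$.

Put $w=\theta^{-\phi}$, and let $W$ consist of all weights obtained in this way. For an edge $v\to u$ we have
$$w_us_{uv}/w_v=\theta^{\,k+1-\phi(u)+\phi(v)}.$$
This equals $1$ for the edges $v_{j-1}\to v_j$ and is at most $\theta$ for all others. So the matrix $(w_us_{uv}/w_v)$ is $V+E$, where $V$ is the shift along $\pi$ and $\|E\|_2\le m\theta=\varepsilon$. This proves (1).

A set $\tau$ as in (2) contains a cycle, and therefore a path $\pi$ with $k$ edges. Let $w$ be the weight of $\pi$, and put $\xi=1_\pi/w$. Since $(I-V)1_\pi=e_{v_0}$,
$$\|(I-S)\xi\|_w\le1+\varepsilon\sqrt{k+1}\le2\varepsilon\sqrt{k+1}=2\varepsilon\|\xi\|_w.\qquad∎$$

**Theorem 4.3.** *Let $1\le p<\infty$, $p\ne2$, and $0<\delta,\varepsilon<1$. There are $n$, an $n$-dimensional subspace $X$ of $L_p$ with a 1-unconditional basis, and an operator $T$ on $X$ with unit diagonal and $\|T\|\le3$, such that every set $\sigma$ of at least $\delta n$ coordinates supports a unit vector $x$ with $\|Tx\|\le\varepsilon$. In particular $\|T_\sigma^{-1}\|\ge1/\varepsilon$.*

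*Proof.* Take $m,S,W$ from Lemma 4.2 with parameters $\delta/2$ and $\varepsilon/4$. Take $X$ from Theorem 3.3 with $c=\delta2^{-m-1}$. Put $n=Nm$ and $T=I\otimes(I-S)$. Then $T$ has unit diagonal and $\|T\|\le3$.

Suppose $|\sigma|\ge\delta Nm$. At least $\delta N/2$ of the sections $\sigma_a=\{v:(a,v)\in\sigma\}$ have at least $\delta m/2$ elements. So there is a set $\tau$ with $|\tau|\ge\delta m/2$ such that $\Gamma=\{a:\sigma_a=\tau\}$ has at least $cN$ elements.

Choose $w$ and $\xi$ for $\tau$, and then $A$ and $\gamma$ for $w$ and $\Gamma$. The vector $x=1_A\otimes\xi$ is supported in $\sigma$, and
$$\|Tx\|\le2\gamma\|(I-S)\xi\|_w\le\varepsilon\gamma\|\xi\|_w\le\varepsilon\|x\|.\qquad∎$$

Taking the $\ell_p$-sum of these examples with $\delta=\varepsilon=1/j$ gives an infinite-dimensional version.

**Corollary 4.4.** *For $1\le p<\infty$, $p\ne2$, there is a subspace of $L_p$ with a 1-unconditional basis, and an operator $T$ on it with unit diagonal, such that in every finite partition of the basis some part spans a subspace on which $T$ is not bounded below.*

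**Remark.** The proofs of Theorem 3.3 (for $p>q$) and Lemma 4.2 work with weighted $\ell_q$-norms in place of weighted $\ell_2$-norms, with $k\ge\varepsilon^{-q}$. For $2<q<p$ the resulting lattices are $q$-convex with constant one. They therefore form a lattice anti-Euclidean family in the sense of [4]. So the hypothesis that gives almost uniqueness of unconditional bases in [4, Theorem 4.1] does not give restricted invertibility.

## 5. The size of an invertible submatrix

Let $D(n,\delta,M)$ be the least $D$ with the following property: every operator $T$ with unit diagonal and $\|T\|\le M$, on any $n$-dimensional lattice, has a principal submatrix with $|\sigma|\ge\delta n$ and $\|T_\sigma^{-1}\|\le D$.

**Theorem 5.1.** *For each $M\ge5$ there are $c,C,\delta_0>0$ such that, whenever $1/n\le\delta\le\delta_0$,*
$$c\exp\Big(\frac{c\log n}{\log(1/\delta)}\Big)\le D(n,\delta,M)\le\exp\Big(\frac{C\log n}{\log(1/\delta)}\Big).$$

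The upper estimate is a quantitative form of the result in [3]. The lower estimate is the new part.

*Proof of the upper estimate.* Put $X$ in normal position and let $S=I-T$, so that $\|S\|_X\le2M$. Apply Lemma 3.1 with $x=1$ and $y=1/n$. The resulting weight satisfies $1/(\sqrt2n)\le w_i\le\sqrt2$. Hence $\|R\|_X\le2n^2\|R\|_w$ for every operator $R$.

Let $r=\lfloor1/\delta\rfloor$. If $\delta_0$ is small, paving gives a set $\sigma$ with $|\sigma|\ge\delta n$ and
$$\|S_\sigma\|_w\le4K_GC_0Mr^{-1/8}\le r^{-1/16}.$$
Then $\|S_\sigma^j\|_X\le1/2$ for $j=\lceil16\log(4n^2)/\log r\rceil$. The Neumann series gives $\|T_\sigma^{-1}\|_X\le2(2M)^j$. ∎

*Proof of the lower estimate.* Let $d=\lceil\delta^{-8}\rceil$ and $b=\lceil d^{3/4}\rceil$. Let $k$ be the largest integer with $d^{7k}\le n$. We show that $D(n,\delta,5)\ge2^k-2$, and we may assume $k\ge2$.

Take a graph from Lemma 4.1 with $g=7k$. Every ball of radius at most $3k$ induces a tree. Let $Q$ be the adjacency matrix divided by $b$. Let $S$ be the signed adjacency matrix from Section 2, also divided by $b$. If $\delta_0$ is small, then
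$$2\|S\|_2\le b^{-1/4}\le\tfrac12,\qquad2\sqrt d/b\le b^{-1/4},\qquad1+d/b\le b.$$
Define a lattice norm by
$$\|x\|=\max\Big\{\max_{0\le j<2k}2^{-j}\|Q^j|x|\,\|_\infty,\ \ b^{-k/2}\|x\|_2\Big\}.$$

A tree of maximum degree $d$ has adjacency norm at most $2\sqrt d$. So each row of $Q^{2k}$ has $\ell_2$-norm at most $(2\sqrt d/b)^{2k}\le b^{-k/2}$. Thus $\|Q^{2k}|x|\,\|_\infty\le\|x\|$. Since $|Sx|\le Q|x|$ and $\|S\|_2\le1$, it follows that $\|S\|\le2$. Hence $T=I-2S$ has unit diagonal and norm at most $5$.

Now let $|\sigma|\ge\delta n$. By Lemma 4.1, $\sigma$ contains a complete $b$-ary tree $\mathcal T$ of depth $k$. Let $v$ be its root and $B$ its set of $b^k$ leaves. For $u\in B$, let $\epsilon_u$ be the product of the signs along the path from $u$ to $v$. Put $x=\sum_{u\in B}\epsilon_ue_u$.

We claim that $\|x\|=1$. Clearly $b^{-k/2}\|x\|_2=1$. Let $U$ be the ball of radius $3k$ about $v$, which induces a tree. Define $h(u)=b^{-\operatorname{dist}(u,\mathcal T)}$ on $U$, the distance being measured in that tree. At a vertex of $\mathcal T$,
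$$Q_Uh\le(b+1+d/b)/b\le2.$$
Any other vertex of $U$ has exactly one neighbour closer to $\mathcal T$, so there $Q_Uh\le(b+d/b)h/b\le2h$. Walks of length less than $2k$ starting in $B$ stay in $U$, and $|x|\le h\le1$. Hence $Q^j|x|\le2^j$ for $j<2k$, which proves the claim.

Since $\|2S_\sigma\|_2\le1/2$, we have $T_\sigma^{-1}x=\sum_{j\ge0}(2S_\sigma)^jx$. Consider the coordinate at $v$.

- A walk of length less than $2k$ from $u\in B$ to $v$ lies in the tree $U$, so its sign is $\epsilon_u$. The terms with $j<2k$ are therefore nonnegative.
- The term with $j=k$ equals $2^kb^{-k}|B|=2^k$.
- The remaining terms have total modulus at most $\sum_{j\ge2k}b^{-j/4}b^{k/2}\le2$.

Thus $\|T_\sigma^{-1}x\|\ge2^k-2$. ∎

**Remark.** For fixed large $D$, the size that can be guaranteed is therefore $n^{1-\varepsilon}$ with $\varepsilon$ of order $1/\log D$. We do not know whether the Haar basis of $L_p$ has the restricted invertibility property.

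## 6. A further application: distances between lattices

**Theorem 6.1.** *For each $\eta>0$ there is $C$ such that any two $n$-dimensional lattices satisfy $d(X,Y)\le Cn^{5/9+\eta}$.*

As in [13] and [9], we use block orthogonal matrices. Our contribution is the choice of the blocks and of their size. That choice rests on a lemma about real functions.

Let $J=[-\frac12,\frac12]$. A *profile* is a nonincreasing 1-Lipschitz function $k:J\to[0,1]$ with $k(\frac12)=0$. For profiles $k$ and $l$, put
$$f(x)=-x-2k(x),\qquad g(x)=-x-2l(x),\qquad k_0=k(-\tfrac12),\qquad l_0=l(-\tfrac12).$$
Write $\bar f(x)=\max\{f(x'):x'\in J,\ x'\ge x\}$, and define $\bar g$ likewise. Let $A(\tau)$ be the smaller of
$$k(\tau)+\max\{\bar g(-\tau-k(\tau)),\,k_0-\tfrac12\},\tag{6.1}$$
$$\tau+2k(\tau)-2l(\tfrac12-k(\tau)).\tag{6.2}$$
Define $B(\tau)$ by interchanging $k$ and $l$.

We use three simple facts, and their counterparts for $l$.

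- Neither expression decreases if $k(\tau)$ is replaced by a larger number in $[0,1]$.
- $A\le-f$.
- The function $f(x)+k(x)=-x-k(x)$ is nonincreasing. Hence $k_0-\frac12\le-f(x)-k(x)$ and $\bar f(x)\le-x-k(x)$.

**Lemma 6.2.** *If $k_0+l_0\le1$, then $\min_J(A+B)\le1/9$.*

*Proof.* Suppose that $A+B\ge v>1/9$ on $J$. Let $f$ and $g$ attain their maxima $a$ and $b$ at $p$ and $q$. By symmetry assume $p\le q$. Put $\lambda=l(q)$ and $\rho=b+\lambda=-q-\lambda$. Then $k_0-\frac12\le-a-k(p)$ and $l_0-\frac12\le-\rho$.

At $\tau=\frac12$, (6.1) gives $\max(b,k_0-\frac12)+\max(a,l_0-\frac12)\ge v$. Three of the four possible sums are nonpositive, so $a+b\ge v$. In particular $A\le b+k$.

For $\tau\ge q$ we have $l(\tau)\le\lambda$. Using (6.1) for $B$ gives
$$k(\tau)\ge v-\max\{0,\ \rho+\bar f(-\tau-\lambda)\}.\tag{6.3}$$
For $\tau\le q$ we have $l(\tau)\le-\rho-\tau$. With $\tau'=\frac12+\rho+\tau$, (6.2) gives $B(\tau)\le-\tau-2\rho-2k(\tau')$. Combining this with $A\le b+k$ and with $A\le-f$, we get
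$$k(\tau)\ge v+\tau-q+2k(\tau'),\qquad k(\tau)\ge\rho+\tfrac v2+k(\tau').\tag{6.4}$$
Taking $\tau=q$ shows that $k(q)\ge\max(v,\rho+\frac v2)$, and hence $f(q)\le-b-v$. Taking $\tau=-\frac12$ in the second inequality gives
$$k(p)+\lambda+k(\rho)\le\tfrac12-\tfrac32v<3v.\tag{6.5}$$
In particular $\lambda<2v$.

*Step 1: $\bar f(q)\le-\rho$.* Suppose instead that $y=\bar f(q)=f(r)>-\rho$, where $r\ge q$. Then $r<\rho$. By (6.3), $k(\rho)\ge v-\rho-y$, so (6.5) gives $k(q)<2v+b+y$. Put $\mu=y+k(r)=-r-k(r)$. Then
$$\mu\le f(q)+k(q)\le k(q)-b-v<v+y,$$
so $k(r)<v$.

Suppose $\tau\ge r$ and $-\tau-l(\tau)\ge q$. Then $B(\tau)\le l(\tau)+y$. If the maximum in (6.1) were its second entry, we would have
$$A(\tau)+B(\tau)\le\mu+\lambda+k_0-\tfrac12\le\lambda-2v<0.$$
So for such $\tau$,
$$A(\tau)\le k(r)+\bar g(-\tau-k(\tau)),\qquad B(\tau)\le l(\tau)+y.\tag{6.6}$$
This applies to $\tau=r$. Since $\bar g(\mu)\le-\mu-l(\mu)$, it yields $l(r)-l(\mu)\ge v$. Hence $\mu>r$ and $l(\mu)<v\le k(q)$.

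As $\mu\le-q-k(q)$, we obtain $-\mu-l(\mu)\ge q$. So (6.6) holds on all of $[r,\mu]$, and on this interval $-\tau-k(\tau)\ge r$.

Let $g$ attain $\bar g(r)$ at $z\ge r$. If $z\le\mu$, then $A(z)+B(z)\le k(r)+g(z)-g(z)<v$. If $z>\mu$, then
$$A(\mu)+B(\mu)\le k(r)+\bar g(\mu)+l(\mu)+y\le0.$$
Both are contradictions.

*Step 2.* Let $u\in[p,q]$ be the largest point of that interval with $f(u)=-\rho$. Then $\bar f(u)=-\rho$. From $(\rho-u)/2=k(u)\ge k(q)$ we get
$$u\le\rho-2v,\qquad u\le-\rho-v.\tag{6.7}$$
Put $\tau=q-u-\frac12$, which lies in $[-\frac12,q]$. Then $\tau'=-u-\lambda\ge q$, and (6.3) gives $k(\tau')\ge v$. By (6.4),
$$k(\tau)\ge3v-u-\tfrac12,\qquad k(\tau)\ge\rho+\tfrac32v.\tag{6.8}$$
There are three cases.

If $\tau\ge u$, then $2k(\tau)\le2k(u)=\rho-u$. Adding the two inequalities in (6.8) gives $9v\le1$.

If $\tau<p$, use $p\le u-a-\rho$ and $a\ge v-b$ to get
$$k(\tau)\le k(p)+p-\tau\le\tfrac32(u+\rho)+\tfrac12-v.$$
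By (6.8), $3u+\rho\ge5v-1$. By (6.7), $3u+\rho\le-4v$. Again $9v\le1$.

Finally suppose $p\le\tau<u$. Then $k(\tau)\le k(p)\le(\frac12-a)/2$, and (6.8) gives $q\ge4v-\frac12$. Put $s=(\tau+u)/2=(q-\frac12)/2$. Then $s'=-s-\lambda\ge q$. Choose $x\in[s,u]$ with $f(x)=\bar f(s)\ge-\rho$. By (6.3) at $s'$ and (6.4) at $s$,
$$k(s)\ge\tfrac32v-f(x)=\tfrac32v+x+2k(x).$$
But $k(s)\le k(x)+x-s$ and $k(x)\ge v$. So $-s\ge\frac52v$, that is, $q\le\frac12-5v$. Once more $9v\le1$. ∎

*Proof of Theorem 6.1.* It suffices to prove the following: for each $\eta>0$ and all large $n$, any two lattices on $[n]$ have coordinate subspaces of equal dimension at least $n^{1-\eta}$, at distance at most $n^{5/9+\eta}$. Indeed, applying this repeatedly splits both lattices into $N=O(n^\eta\log n)$ corresponding pieces, and then $d(X,Y)\le CN^2n^{5/9+\eta}$.

Suppose the statement fails for a sequence of pairs with $n\to\infty$. We pass to subsequences freely.

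*Profiles.* Put $X$ and $Y$ in normal position. In each, choose $n^{1-o(1)}$ coordinates on which the numbers $\|e_i\|$ agree within a factor $2$. Say they are $n^{-k_0+o(1)}$ in $X$ and $n^{-l_0+o(1)}$ in $Y$. The dual norms divided by $n$ are again in normal position, with exponents $1-k_0$ and $1-l_0$. So we may assume $k_0+l_0\le1$.

For a set $\Omega$ of the chosen coordinates of $X$ and $0\le s\le1$, define $K_\Omega(s)\in[0,1]$ by
$$n^{-K_\Omega(s)}=\max\{\|1_E\|_X:\ E\subset\Omega,\ |E|\le n^s\}.$$
Let $\varepsilon=1/\lceil(\log n)^{1/4}\rceil$. Replace $\Omega$ by a subset of at least half its size whenever this raises $K_\Omega(s)$ by more than $\varepsilon$ at some multiple $s$ of $\varepsilon$. This happens at most $2\varepsilon^{-2}$ times, so at the end $|\Omega|=n^{1-o(1)}$.

The function $K_\Omega$ is nonincreasing. Up to $o(1)$, it is 1-Lipschitz and vanishes at $1$. So we may assume that it converges uniformly to a function $K$. Then $k(x)=K(\frac12+x)$ is a profile with $k(-\frac12)=k_0$. Define $L$ and $l$ from $Y$ in the same way.

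*Blocks.* Fix $t=\frac12+\tau<1$ and put $\kappa=K(t)$. Let $d=\lfloor n^{t_n}\rfloor$, where the $t_n$ are multiples of $\varepsilon$ tending to $t$. Every subset of $\Omega$ of at least half its size contains a set $F$ with $|F|\le d$ and $\|1_F\|_X\ge n^{-\kappa-o(1)}$.

Take a nonnegative norming functional $z$ for $1_F$. A suitable set $E\subset F$ of its largest coordinates satisfies $|E|\min_Ez\ge\|1_F\|_X/(1+\log n)$. Hence
$$\frac1{|E|}\sum_{i\in E}|x_i|\le n^{\kappa+o(1)}\|x\|_X\qquad(x\in X).\tag{6.9}$$
Remove such sets until half of $\Omega$ is covered. Group them into unions of between $d$ and $2d$ points, and trim each union to $d$ points. This gives $n^{1-t-o(1)}$ disjoint blocks of size $d$, each satisfying (6.9). Do the same in $Y$, and keep equally many blocks in the two lattices.

*The operator.* There is an orthogonal $d\times d$ matrix $O$ such that
$$|\langle Ox,y\rangle|\le\sqrt{8ij(i+j)\log(2d)/d}$$
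whenever $|x|,|y|\le1$ and their supports have sizes $i$ and $j$. Indeed, for a random $O$ and fixed sign vectors, concentration on the sphere bounds the probability of failure by $2(2d)^{-4(i+j)}$. There are at most $(2d)^{i+j}$ such pairs, and convexity handles the other vectors. Let $U$ map the blocks of $X$ onto those of $Y$, each by $O$.

To bound $\langle Ux,y\rangle$ for $x\in B_X$ and $y\in B_{Y^*}$, discard entries below $n^{-10}$ and split into dyadic level sets. Then sort the blocks by the dyadic sizes of their intersections with these sets. This costs a factor $O(\log^4n)$.

So we may assume that $|x|$ and $|y|$ are indicators that meet the same $n^\mu$ blocks, in about $n^\alpha$ and $n^\beta$ points per block. From now on we omit $o(1)$ terms in exponents. We have $0\le\alpha,\beta\le t$ and $0\le\mu\le1-t$, and
$$\log_n|\langle Ux,y\rangle|\le\mu+\tfrac12\big(\alpha+\beta+\max(\alpha,\beta)-t\big),$$
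$$\log_n\|y\|_{Y^*}\ge\mu+\beta+L(\mu+\beta),$$
$$\log_n\|x\|_X\ge\max(\mu+\alpha-1,\ \alpha-t-\kappa,\ -k_0).$$
The last line uses normal position, (6.9), and a single coordinate, in that order. Thus $\log_n\|U\|$ is at most the largest value of
$$\Phi=\tfrac12\big(\alpha-\beta+\max(\alpha,\beta)-t\big)-L(\mu+\beta)+\min(1-\mu-\alpha,\ t+\kappa-\alpha,\ k_0).$$

Dropping $k_0$ from the minimum, and using that $L$ is nonincreasing and 1-Lipschitz, we get
$$\Phi\le\tfrac t2+\min(1-\mu-t,\kappa)-L(\mu+t)\le\tfrac t2+\kappa-L(1-\kappa).$$

For a second bound, suppose first that $\beta\ge\alpha$. Averaging the last two entries of the minimum gives $\Phi\le\frac12(\kappa+k_0)$. If $\alpha\ge\beta$, put $G(s)=\frac{1-s}2-L(s)$, which is $\frac12$-Lipschitz. Then
$$\Phi\le G(\mu+\beta)+\tfrac\kappa2-\tfrac12|\mu-(1-t-\kappa)|\le\tfrac\kappa2+\max_{s\ge1-t-\kappa}G(s).$$

Since $G(\frac12+x)=\frac14+\frac12g(x)$, these bounds say that $\log_n\|U\|\le\frac14+\frac12A(\tau)$. The same argument gives $\log_n\|U^{-1}\|\le\frac14+\frac12B(\tau)$.

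By Lemma 6.2 and continuity, we can choose $\tau<\frac12$ with $A(\tau)+B(\tau)\le\frac19+\eta$. The two coordinate subspaces then have dimension $n^{1-o(1)}$ and are at distance at most $n^{5/9+\eta/2+o(1)}$. This contradicts the choice of the sequence. ∎

## References

1. D. Alspach and S. Tong, *Subspaces of $L_p$, $p>2$, determined by partitions and weights*, Studia Math. 159 (2003), 207–227.
2. Y. Bilu and N. Linial, *Lifts, discrepancy and nearly optimal spectral gap*, Combinatorica 26 (2006), 495–519.
3. J. Bourgain and L. Tzafriri, *Invertibility of "large" submatrices with applications to the geometry of Banach spaces and harmonic analysis*, Israel J. Math. 57 (1987), 137–224.
4. P. G. Casazza and N. J. Kalton, *Uniqueness of unconditional bases in Banach spaces*, Israel J. Math. 103 (1998), 141–175.
5. W. J. Davis, *Embedding spaces with unconditional bases*, Israel J. Math. 20 (1975), 189–191.
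6. P. Erdős, *Graph theory and probability*, Canad. J. Math. 11 (1959), 34–38.
7. A. Giannopoulos and V. D. Milman, *Euclidean structure in finite dimensional normed spaces*, Handbook of the Geometry of Banach Spaces I, North-Holland, 2001, 707–779.
8. W. B. Johnson and L. Jones, *Every $L_p$ operator is an $L_2$ operator*, Proc. Amer. Math. Soc. 72 (1978), 309–312.
9. J. Lindenstrauss and A. Szankowski, *On the Banach–Mazur distance between spaces having an unconditional basis*, Aspects of Positivity in Functional Analysis, North-Holland Math. Stud. 122 (1986), 119–136.
10. J. Lindenstrauss and L. Tzafriri, *Classical Banach Spaces II*, Springer, 1979.
11. G. Ya. Lozanovskii, *On some Banach lattices*, Siberian Math. J. 10 (1969), 419–431.
12. A. W. Marcus, D. A. Spielman and N. Srivastava, *Interlacing families II: Mixed characteristic polynomials and the Kadison–Singer problem*, Ann. of Math. 182 (2015), 327–350.
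13. N. Tomczak-Jaegermann, *The Banach–Mazur distance between symmetric spaces*, Israel J. Math. 46 (1983), 40–66.
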